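\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\begin{document}

\title[Ill-posedness with the no-slip condition]{$L^\infty$ ill-posedness for the compressible Navier--Stokes equations with the no-slip condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the whole space, on the torus, and in domains with slip, the compressible Navier--Stokes equations can be solved with densities that are merely bounded. Whether this theory extends to the no-slip condition has remained open. We prove that it does not, in any smooth bounded domain of dimension two or three and for any physical viscosities. For a generic positive continuous initial density, every finite energy weak solution with $H^1_0$ initial velocity has unbounded density on every interval $(0,t)$. The same happens when an arbitrarily small density jump meets the wall at a right angle. We also obtain norm inflation from smooth data near equilibrium, and non-existence in the critical spaces $B^{d/p}_{p,r}$ for every $r>1$.
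\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The compressible Navier--Stokes equations}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a smooth bounded domain. A barotropic viscous fluid which adheres to the wall is governed by
\begin{gather}
\partial_t\rho+\dv(\rho u)=0,\label{mass}\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P=Lu,\label{mom}\\
u|_{\partial\Omega}=0,\qquad (\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).\label{bc}
\end{gather}
Here $P=P(\rho)=a\rho^\gamma$ with $a>0$ and $\gamma\ge1$, and $L=\mu\Delta+(\mu+\lambda)\nabla\dv$ with constants $\mu>0$ and $2\mu+d\lambda\ge0$. We write
$$\E(v,\xi)=\int_\Omega\mu\nabla v:\nabla\xi+(\mu+\lambda)\dv v\dv\xi,\qquad H(\rho)=\rho\int_1^\rho\frac{P(s)}{s^2}\,ds.$$

By a \emph{weak solution} on $(0,T)$ we mean a finite energy weak solution. Thus $0\le\rho\in C_w([0,T];L^\gamma)$, $u\in L^2(0,T;H^1_0)$, \eqref{mass}--\eqref{bc} hold in the sense of distributions, \eqref{mass} still holds after extension by zero to $\R^d$, and for a.e.\ $t$
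\begin{equation}\label{energy}
\int_\Omega\Big(\tfrac12\rho|u|^2+H(\rho)\Big)(t)+\int_0^t\E(u,u)\le\int_\Omega\tfrac12\rho_0|u_0|^2+H(\rho_0).
\end{equation}
Such solutions exist for all time when $\gamma>d/2$ (\cite{Lions}, \cite{FNP}). It is not known in general whether they are unique, so our statements will concern all of them.

\begin{defn}
An initial density $\rho_0$ \emph{loses boundedness instantly} if, for every $u_0\in H^1_0(\Omega)$, every $T>0$ and every weak solution on $(0,T)$ with data $(\rho_0,u_0)$, we have $\rho\notin L^\infty((0,T)\times\Omega)$.
\end{defn}

\subsection{Previous results on bounded densities}
In the whole space, Hoff \cite{Hoff95} constructed global solutions of small energy whose density is only measurable and stays between two positive constants. Bounded densities were then treated on the torus (\cite{Des}, \cite{DM}), in near-critical settings \cite{DFP}, and under slip conditions (\cite{Hoff05}, \cite{CaiLi}). The same bound on $\rho$ underlies the classical solutions with large oscillations of \cite{HLX}. These works rely on the effective viscous flux $G=(2\mu+\lambda)\dv u-P$ being more regular than $P$. Since
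$$(2\mu+\lambda)(\partial_t+u\cdot\nabla)\log\rho=-P-G,$$
a bound on $G$ gives a bound on $\rho$.

The no-slip condition provides no boundary condition for $G$, and the known results ask for more than boundedness. Matsumura and Nishida \cite{MN} work in $H^3$. Perepelitsa \cite{Per} uses H\"older norms of the density and restricts the viscosities. Fan and Li \cite{FanLi} allow large oscillations, but require H\"older and Sobolev bounds on $\rho_0$ near the wall. Danchin and Tolksdorf \cite{DT} prove local well-posedness for $\rho_0\in B^{d/p}_{p,1}$, $d-1<p<2d$. Most recently, Wang and Zhong constructed weak solutions in the half-plane in an $L^p$ framework which allows unbounded densities \cite{WZ1}, and studied the flux in the disk through its Green function \cite{WZ2}. These works leave open whether a bounded density stays bounded, even for a short time and close to equilibrium.

\subsection{How ill-posedness arises at a wall}
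Elgindi and Masmoudi \cite{EM} showed that an equation of the form
$$\partial_tf+u\cdot\nabla f=R(f),$$
with $u$ Lipschitz and $R$ a singular integral operator, is ill-posed on $L^\infty$ under a mild condition on $R$. One chooses bounded data for which $R(f_0)$ has a logarithmic singularity, and shows along the characteristics that the transport cannot remove the resulting growth.

A no-slip wall puts the pressure in this situation. For motivation, take the half-plane and neglect inertia, so that $Lu=\nabla P$. Then $G+i\mu\operatorname{curl}u$ is holomorphic, and the boundary condition gives
$$G=-\frac{2\mu}{3\mu+\lambda}\operatorname{Re}\mathcal{B}P,$$
where $\mathcal B$ is the Bergman projection. Hence
$$\partial_tP+u\cdot\nabla P=\frac{\gamma P}{2\mu+\lambda}\Big(\frac{2\mu}{3\mu+\lambda}\operatorname{Re}\mathcal BP-P\Big),$$
and $\mathcal B$ is unbounded on $L^\infty$. If $P$ has the same angular profile on $N$ dyadic scales around a boundary point, the fluid near that point can be compressed at a rate of order $N$.

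There are three difficulties. A bound on $\rho$ does not make $u$ Lipschitz, so the commutator estimate of \cite{EM} is not available. An expansion in time gives growth only by a fixed amount, since the compression deforms the profile that causes it. Finally, inertia must be controlled for a solution of which we know only the energy inequality. We compare the flow, on each scale separately, with a linear flow. We then show that these linear flows follow an ordinary differential equation, which can be analyzed up to arbitrarily large compressions.

\subsection{The results of the paper}
We begin with the simplest discontinuous data. Let $x_0\in\partial\Omega$, and choose coordinates in which $x_0=0$ and $e_d$ is the inner unit normal. We say that $\rho_0$ has a \emph{jump of angle $\theta\in(0,\pi)$} at $x_0$ if, for such a choice of coordinates and some constants $\rho_+>\rho_->0$,
$$\lim_{r\to0}r^{-d}\int_{\Omega\cap B_r}\big|\rho_0-\rho_--(\rho_+-\rho_-)\mathbf 1_{\{x_1>x_d\cot\theta\}}\big|\,dx=0.$$
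This holds whenever a piecewise continuous density jumps across a $C^1$ interface transverse to the wall. The angle $\theta$ is measured inside the denser fluid.

\begin{thm}\label{T1}
Let $\rho_0$ lie between two positive constants and have a jump of angle $\theta$ at some boundary point.

(I) If $\theta\ge\pi/2$, then $\rho_0$ loses boundedness instantly.

(II) For any $\theta$, any $u_0\in H^1_0$ and any $T>0$, there is no weak solution on $(0,T)$ for which both $\rho$ and $1/\rho$ are bounded.
\end{thm}

For example, (I) applies to $\rho_0=1+\epsilon\mathbf 1_{\{x_1>0\}}$ in the unit ball, for every $\epsilon>0$. Continuity of the data does not help.

\begin{thm}\label{T2}
(I) The densities which lose boundedness instantly contain a dense $G_\delta$ subset of $\{\rho_0\in C(\overline\Omega):\min\rho_0>0\}$.

(II) Let $\varpi$ be a concave modulus of continuity with $\int_0^1\varpi(s)\frac{ds}{s}=\infty$, and let $\epsilon>0$. There is a $\rho_0$ with modulus of continuity $\epsilon\varpi$ and $\|\rho_0-1\|_{L^\infty}\le\epsilon$ which loses boundedness instantly.

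(III) Let $X=W^{1,d}(\Omega)$, or $X=B^{d/p}_{p,r}(\Omega)$ with $1\le p<\infty$ and $1<r\le\infty$. For every $\epsilon>0$ there is a continuous $\rho_0$ with $\|\rho_0-1\|_{X\cap L^\infty}\le\epsilon$ which loses boundedness instantly.
\end{thm}

\begin{thm}\label{T3}
Let $X$ be as above and $0<\epsilon<1$. There is a $\rho_0\in C^\infty(\overline\Omega)$ with $\|\rho_0-1\|_{X\cap L^\infty}\le\epsilon$ such that every weak solution on $(0,\epsilon)$ with data $(\rho_0,0)$ satisfies $\|\rho\|_{L^\infty((0,\epsilon)\times\Omega)}>1/\epsilon$.
\end{thm}

\begin{rema}
(1) In view of \cite{DT}, the condition $r>1$ in Theorem \ref{T2} is sharp for $d-1<p<2d$.

(2) If $d=2$, or if $\lambda<7\mu$, a strong solution can break down only if its density becomes unbounded (\cite{SZ}, \cite{SWZ}). In these cases the growth in Theorem \ref{T3} takes place while the strong solution exists.

(3) We prove that $\rho$ is unbounded on every time interval $(0,T)$. We do not claim that $\rho(t)$ is unbounded for each fixed $t$. For acute angles we do not decide which of $\rho$ and $1/\rho$ is unbounded.
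\end{rema}

\subsection{Comparison with some recent results}
The closest earlier work on jumps is that of Hoff and Perepelitsa \cite{HP}. They showed that, with a slip condition, an interface transverse to the wall becomes tangent to it instantly. The ill-posedness of \cite{CMZ} concerns Besov spaces with large $p$ in the whole space. The implosions of \cite{MRRS} are driven by inertia and start far from equilibrium. Here the density starts close to a constant, there is no vacuum initially, and inertia is an error term.

Besides the mechanism of \cite{EM}, we borrow several ideas from the study of the Euler equations. Lemma \ref{scale} is in the spirit of the key lemma of Kiselev and \v Sver\'ak \cite{KS}. Arguing by contradiction at a hyperbolic point follows Elgindi and Jeong \cite{EJ}. Passing from mild to strong ill-posedness through a nonlinear leading order model follows Elgindi and Shikh Khalil \cite{ES}. Ordinary differential equations in the variable $t\log(1/r)$ were used for corners of vortex patches in \cite{EJpatch} and \cite{EJo}. Proposition \ref{inertia} combines Hoff's estimates \cite{Hoff95}, the splitting of the velocity used in \cite{SWZ} and \cite{Per}, and the relative energy method \cite{FJN}.

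\subsection{Brief outline of the paper}
Section 2 states a quantitative result at one boundary point, and Section 3 proves it. Section 4 applies it to jumps, and Section 5 to continuous and smooth densities.

\section{The Building Block: A Result at One Boundary Point}

\subsection{Preliminaries and notations}
Throughout, $0\in\partial\Omega$, the inner unit normal at $0$ is $e_d$, $x=(x',x_d)$, and $\Omega_r=\Omega\cap B_r$. We fix $r_0\le1$ so small that $\Omega_{8r_0}$ is the part of $B_{8r_0}$ above a graph of slope at most $1/10$, and we put $r_j=2^{-j}r_0$. The set $\Omega_r$ differs from the half-ball by a set of measure $O(r^{d+1})$. We fix a smooth $0\le\chi\le1$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. We write $\|\cdot\|_s$ for the norm of $L^s(\Omega)$, and
$$\|g\|_{(r)}=r^{-d/2}\|g\|_{L^2(\Omega_r)},\qquad\osc(g,r)=\inf_{c\in\R}\|g-c\|_{(r)}.$$

Let $V[p]$ be the solution $v\in H^1_0(\Omega)$ of $Lv=\nabla p$. Note that $V$ annihilates constants. We use the following standard facts about the Lam\'e system (see \cite{ADN}, \cite{SWZ}). For $1<s<\infty$,
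\begin{equation}\label{ell}
\|\nabla V[p]\|_s\le C\|p\|_s,\quad\text{and } L:W^{2,s}\cap W^{1,s}_0\to L^s\text{ is an isomorphism.}
\end{equation}
If $v\in H^1_0(\Omega)$ and $Lv=0$ in $\Omega_r$, with $r\le4\operatorname{diam}\Omega$, then
\begin{equation}\label{loc}
\sup_{\Omega_{r/2}}\big(|\nabla v|+r|\nabla^2v|\big)\le Cr^{-d/2}\|\nabla v\|_2.
\end{equation}

If a weak solution has bounded density, then $\rho\in C([0,T];L^2)$ and \eqref{mass} can be renormalized (\cite{DL}, \cite{FNP}). In particular, for $k=1,2$,
\begin{equation}\label{ren}
\partial_tP^k+\dv(P^ku)+(k\gamma-1)P^k\dv u=0,
\end{equation}
with test functions that need not vanish on $\partial\Omega$. Renormalizing with $H$ turns \eqref{energy} into
\begin{equation}\label{kin}
\frac12\int_\Omega\rho|u|^2(t)+\int_0^t\E(u,u)\le\frac12\int_\Omega\rho_0|u_0|^2+\int_0^t\!\!\int_\Omega P\dv u.
\end{equation}

\subsection{The model equation}
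Let $\Pi(y)=\frac{2}{|\mathbb S^{d-1}|}\frac{y_d}{|y|^d}$ be the Poisson kernel. Define a vector kernel $K$ by $K_i=k_i\partial_i\Pi$, where
$$k_i=\frac{2}{3\mu+\lambda}\quad(i<d),\qquad k_d=\frac{2\mu}{(3\mu+\lambda)(2\mu+\lambda)}.$$
It is homogeneous of degree $-d$ and has mean zero on the upper half-sphere $\mathbb S_+$.

For $b\in\R^d$ with $b_d>0$, let $F_bx=(x',0)+x_db$. These are the linear maps which preserve the half-space and fix its boundary, and $\det F_b=b_d$. Let $f$ be measurable and homogeneous of degree zero on $\R^d$, with $|f|\le1$. We set
\begin{equation}\label{G}
\begin{split}
\mathcal G(b)&=b_d^{-\gamma}\int_{\mathbb S_+}f(F_b^{-1}\omega)K(\omega)\,d\omega\\
&=b_d^{-\gamma}\int_{\R^{d-1}}f(b_dy'-b',1)K(y',1)\,dy'.
\end{split}
\end{equation}
The first formula gives $|\mathcal G(b)|\le Cb_d^{-\gamma}$. The substitution $x'=b_dy'-b'$ in the second shows that $\mathcal G$ is smooth on $\{b_d>0\}$. The \emph{model equation} associated with $f$ is
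\begin{equation}\label{model}
z\frac{dB}{dz}(z)=B_d(z)\int_0^z\mathcal G(B(z'))\,dz',\qquad B(0)=e_d.
\end{equation}
After dividing by $z$ and integrating, the contraction principle gives a unique maximal $C^1$ solution with $B_d>0$. If $B_d$ stays between two positive constants, then $dB/dz$ is bounded and the solution is global.

We will see that $F_{B(ts)}$ approximates the flow at time $t$ on a given scale, where $s$ is the total amplitude of the profile $f$ on all larger scales.

\subsection{The main result}

\begin{thm}\label{main}
Let $f$ be as above and $M\ge1$. Suppose that $B$ exists on $[0,z_*]$ and $B_d(z_*)\notin[M^{-2},M^2]$. Then there is an $\eta>0$ with the following property. Let $M^{-1}\le\rho_0\le M$ and $\|u_0\|_{H^1}\le M$. Assume that for some $N$ and some numbers $c_j,\alpha_j\in[0,P(M)]$,
\begin{equation}\label{hyp}
1+\sum_{j=0}^{N-1}\|P(\rho_0)-c_j-\alpha_jf\|_{(r_j)}\le\eta S,\qquad S:=\log2\sum_{j=0}^{N-1}\alpha_j.
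\end{equation}
Put $t_*=z_*/S$.

(i) If $B_d(z_*)<M^{-2}$, no weak solution on $(0,t_*)$ satisfies $\rho\le M$.

(ii) If $B_d(z_*)>M^2$, no weak solution on $(0,t_*)$ satisfies $M^{-1}\le\rho\le M$.
\end{thm}

\begin{rema}
The amplitudes $\alpha_j$ may be arbitrarily small. Only their sum has to be large.
\end{rema}

\section{Proof of Theorem \ref{main}}

\subsection{The singular integral}
If $v$ is $C^1$ near $0$ and vanishes on $\partial\Omega$, then $\nabla v(0)=\partial_dv(0)\otimes e_d$. We first compute this vector.

\begin{lemm}\label{kernel}
If $p\in L^\infty(\Omega)$ vanishes near $0$, then
$$\Big|\partial_dV[p](0)-\int_\Omega pK\Big|\le C\|p\|_\infty.$$
\end{lemm}

\begin{proof}
By \eqref{ell}, \eqref{loc} and approximation, we may assume that $p$ is smooth. Let $v=V[p]$, $\zeta=\partial_dv(0)$, and
$$\Sigma=\mu\nabla v+((\mu+\lambda)\dv v-p)I,$$
so that $\dv\Sigma=0$. Let $\Gamma$ be harmonic away from $0$ with $\nabla\Gamma=\frac{2}{|\mathbb S^{d-1}|}\frac{y}{|y|^d}$, so that $\partial_d\Gamma=\Pi$. For a unit vector $\xi$, put
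$$Z=\Pi\xi-\kappa y_d\nabla^2\Gamma\,\xi,\qquad\kappa=\frac{\mu+\lambda}{3\mu+\lambda}.$$
Then $\Delta Z=-2\kappa\nabla(\xi\cdot\nabla\Pi)$ and $\dv Z=(1-\kappa)\xi\cdot\nabla\Pi$. Hence $LZ=0$ away from $0$.

Also $Z=y_d\Theta(y)$, with $\Theta$ homogeneous of degree $-d$, and $\int\Theta(y',1)\,dy'=\xi$. Indeed, $\Pi(\cdot,1)$ has integral one, and every entry of $\nabla^2\Gamma$ is a sum of tangential derivatives because $\Gamma$ is harmonic.

For small $\epsilon>0$, the function $Z^\epsilon=Z(\cdot+\epsilon e_d)$ is smooth on $\overline\Omega$, and $\E(v,Z^\epsilon)=0$. If $n$ is the outer normal, it follows that
$$\int_{\partial\Omega}\Sigma n\cdot Z^\epsilon=\int_\Omega\Sigma:\nabla Z^\epsilon=-\int_\Omega p\dv Z^\epsilon.$$
On $\partial\Omega$ we have $|y_d|\le C|y|^2$ and $|y+\epsilon e_d|\ge c(|y|+\epsilon)$. So $y_d\Theta(y+\epsilon e_d)$ is dominated by $C|y|^{2-d}$, while $\epsilon\Theta(y+\epsilon e_d)$ converges to $\xi$ times the Dirac mass at $0$. In the limit,
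$$\big(\mu\zeta+(\mu+\lambda)\zeta_de_d\big)\cdot\xi=(1-\kappa)\int_\Omega p\,\xi\cdot\nabla\Pi+\int_{\partial\Omega}\Sigma n\cdot Z.$$

Take $\phi\in C^\infty(\overline\Omega)$ with $\phi=0$ on $\partial\Omega$ and $\nabla\phi(0)=e_d$. Then $Y=(y_d-\phi)\Theta$ equals $Z$ on $\partial\Omega$, and $|\nabla Y|\le C|y|^{1-d}\in L^{4/3}(\Omega)$. By \eqref{ell}, the last integral satisfies
$$\Big|\int_{\partial\Omega}\Sigma n\cdot Z\Big|=\Big|\int_\Omega\Sigma:\nabla Y\Big|\le C\|\Sigma\|_4\le C\|p\|_\infty.$$
Since $1-\kappa=2\mu/(3\mu+\lambda)$, taking $\xi=e_1,\dots,e_d$ gives the lemma.
\end{proof}

\subsection{The velocity on one scale}

\begin{lemm}\label{scale}
Let $p\in L^\infty(\Omega)$, $v=V[p]$ and $r\le r_0$. There is a vector $\zeta$, depending linearly and $L^2$-continuously on $p$, such that
\begin{gather*}
\Big|\zeta-\int_{\Omega\setminus B_r}pK\Big|\le C\|p\|_\infty,\\
\|\nabla v-\zeta\otimes e_d\|_{(r)}+r^{-1}\|v-x_d\zeta\|_{(r)}\le C\sum_{i\ge0}2^{-i}\osc(p,2^ir).
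\end{gather*}
\end{lemm}

\begin{proof}
Let $\bar p_s$ be the mean of $p$ on $\Omega_s$, and $q_s=\chi(x/s)(p-\bar p_s)$. Then $\|q_s\|_2\le s^{d/2}\osc(p,s)$, and $V[q_s]=v$ for large $s$. Thus
$$v=V[q_{8r}]+\sum_{s=8r,16r,\dots}v_s,\qquad v_s=V[q_{2s}-q_s],$$
and the sum is finite. We define $\zeta=\sum_s\partial_dv_s(0)=\partial_dV[p-q_{8r}](0)$.

By \eqref{ell} and Hardy's inequality,
$$\|\nabla V[q_{8r}]\|_{(r)}+r^{-1}\|V[q_{8r}]\|_{(r)}\le C\osc(p,8r).$$
The function $q_{2s}-q_s$ is constant on $\Omega_{s/2}$, so $Lv_s=0$ there. By \eqref{loc}, $|\nabla^2v_s|\le Cs^{-1}\osc(p,2s)$ on $\Omega_{2r}$. Taylor's formula at $0$ and summation in $s$ give the second estimate.

For the first, apply Lemma \ref{kernel} to $p-q_{8r}-\bar p_{8r}$. This function vanishes on $\Omega_{4r}$ and equals $p-\bar p_{8r}$ outside $B_{8r}$. The constant is harmless: $\int_{\Omega\setminus B_r}K=O(1)$, because $K$ has mean zero on $\mathbb S_+$.
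\end{proof}

\subsection{The inertial term}

\begin{prop}\label{inertia}
For every $M\ge1$ there are $T_0\in(0,1]$ and $C$ with the following property. If $(\rho,u)$ is a weak solution on $(0,T)$, with $T\le T_0$, $\rho\le M$ and $\|u_0\|_{H^1}\le M$, then $w=u-V[P]$ satisfies
$$\int_0^t\|w\|_{W^{2,4}}\le Ct^{1/8},\qquad0<t\le T.$$
\end{prop}

\begin{proof}
\emph{Step 1: An auxiliary problem.}
Let $v=V[P]$. By \eqref{energy} and \eqref{ell}, $\|u\|_{L^2H^1}+\|v\|_{L^\infty W^{1,6}}\le C$. For $\xi\in H^2\cap H^1_0$ we have $\int v\cdot L\xi=-\int P\dv\xi$. So \eqref{ren} gives
\begin{equation}\label{vt}
\int\partial_tv\cdot L\xi=-\int Pu\cdot\nabla\dv\xi+(\gamma-1)\int P\dv u\dv\xi,
\end{equation}
and therefore $\|\partial_tv\|_2\le C\|\nabla u\|_2$.

Let $0<\delta<1$ and $m=\rho+\delta$. Let $\mathcal X=L^2(0,T;H^2\cap H^1_0)\cap H^1(0,T;L^2)$. For $g\in L^2L^2$ and data in $H^1_0$, the equation $m\partial_tW-LW=g$ has a unique solution in $\mathcal X$. This follows from Galerkin's method with the multiplier $\partial_tW$, and needs no regularity of $m$. We consider
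\begin{equation}\label{aux}
m\dot U=LW,\qquad U=v+W,\qquad\dot U:=\partial_tU+\bar u\cdot\nabla U,\qquad U(0)=u_0,
\end{equation}
first with the drift $\bar u=U$ and then with $\bar u=u$. We have
$$\|\bar u\cdot\nabla U\|_2\le C\|\nabla\bar u\|_2\big(1+\|\nabla W\|_2^{1/2}\|W\|_{H^2}^{1/2}\big).$$
Multiplying \eqref{aux} by $\partial_tW$ and using $\|W\|_{H^2}\le C\|m\dot U\|_2$, we get
\begin{multline}\label{first}
\frac d{dt}\E(W,W)+c\big(\|\sqrt m\dot U\|_2^2+\|W\|_{H^2}^2\big)\\
\le C\|\nabla u\|_2^2+C\big(1+\|\nabla\bar u\|_2^4\big)\big(1+\E(W,W)\big),
\end{multline}
with constants independent of $\delta$.

Take $\bar u=U$. A local solution in $\mathcal X$ exists by contraction. By \eqref{first} it extends to $(0,T)$ if $T_0=T_0(M)$ is small, and
\begin{equation}\label{unif}
\|W\|_{L^\infty H^1}+\|W\|_{L^2H^2}+\|\sqrt m\dot U\|_{L^2L^2}\le C.
\end{equation}

\emph{Step 2: Identification of the limit.}
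By density, $U$ is an admissible test function in \eqref{mom}, and $|U|^2/2$ is admissible in \eqref{mass}. Combine the two resulting identities with \eqref{kin}. For $e=u-U$ this gives
$$\frac12\int\rho|e|^2(t)+\int_0^t\E(e,e)\le-\int_0^t\!\!\int\big[\rho(\partial_tU+u\cdot\nabla U)-LW\big]\cdot e.$$
The bracket equals $\rho(u-\bar u)\cdot\nabla U-\delta\dot U$. Moreover,
$$\int\rho|e|^2|\nabla U|\le C\|\sqrt\rho e\|_2\|\nabla U\|_3\|\nabla e\|_2,\qquad\|\delta\dot U\|_{L^2L^2}\le C\sqrt\delta.$$
Gronwall's lemma yields $\|u-U\|_{L^2H^1}\le C\sqrt\delta$. Letting $\delta\to0$ in \eqref{unif}, we find
\begin{equation}\label{ureg}
\|u\|_{L^\infty H^1}+\|u\|_{L^2W^{1,6}}\le C.
\end{equation}

From now on we take $\bar u=u$, and we write $\dot\xi=\partial_t\xi+u\cdot\nabla\xi$. Problem \eqref{aux} is now linear. By \eqref{ureg} and \eqref{first}, it has a solution on $(0,T)$ satisfying \eqref{unif}. The argument just given shows again that $W\to w$ in $L^2H^1$ as $\delta\to0$.

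\emph{Step 3: An identity.}
Let $\xi\in\mathcal X$. Then $-\E(W,\xi)=\int m\dot U\cdot\xi$ for a.e.\ $t$, and
$$-\frac d{dt}\E(W,\xi)=\int\partial_tW\cdot L\xi+LW\cdot\partial_t\xi=\int\dot U\cdot(m\dot\xi+L\xi)-\mathcal Q,$$
where
$$\mathcal Q=\int(\partial_tv+u\cdot\nabla U)\cdot L\xi+\int LW\cdot(u\cdot\nabla\xi).$$
Since $u\cdot\nabla\xi\in H^1_0$, the last integral equals $-\E(U,u\cdot\nabla\xi)+\int P\dv(u\cdot\nabla\xi)$. The term $\int Pu\cdot\nabla\dv\xi$ cancels with the one in \eqref{vt}. Next, for smooth $U$ and $\xi$,
$$\int(u\cdot\nabla U)\cdot L\xi-\E(U,u\cdot\nabla\xi)=-\E(u\cdot\nabla U,\xi)-\E(U,u\cdot\nabla\xi).$$
On the right, the terms in which $u$ is not differentiated add up to minus the integral of $u\cdot\nabla$ applied to the integrand of $\E(U,\xi)$. After one integration by parts, the right side is the integral of an expression trilinear in $\nabla u$, $\nabla U$ and $\nabla\xi$. The resulting formula extends by density to $U\in W^{1,6}$ and $\xi\in H^2$.

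Splitting $U=v+W$, we obtain $\mathcal Q=\mathcal Q_0(\xi)+\mathcal Q_1(W,\xi)$, with $\mathcal Q_1$ bilinear and
$$|\mathcal Q_0(\xi)|\le C\|\nabla u\|_3\|\nabla\xi\|_2,\qquad|\mathcal Q_1(W,\xi)|\le C\|\nabla u\|_3\|LW\|_2\|\nabla\xi\|_2.$$
Here we used $\|\nabla v\|_6+\|P\|_6\le C$ and $\|\nabla W\|_6\le C\|LW\|_2$. By the Riesz representation theorem, $\mathcal Q_1(W,\xi)=\int LW\cdot A\xi$ for a linear operator $A=A(t)$ with $\|A\xi\|_2\le C\|\nabla u\|_3\|\nabla\xi\|_2$. Hence
\begin{equation}\label{ident}
-\frac d{dt}\E(W,\xi)=\int\dot U\cdot(m\dot\xi+L\xi-mA\xi)-\mathcal Q_0(\xi).
\end{equation}

\emph{Step 4: Duality.}
Given $\varphi\in L^2L^2$, solve the backward problem
$$m\dot\xi+L\xi-mA\xi=\varphi,\qquad\xi(T)=0.$$
It has a solution in $\mathcal X$ by contraction on short intervals. Indeed, $\|u\cdot\nabla\xi\|_2+\|A\xi\|_2\le C\|u\|_{W^{1,6}}\|\nabla\xi\|_2$, and \eqref{ureg} holds. Multiply by $\xi$, and use \eqref{mass} and
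$$\delta\int|\dv u||\xi|^2\le C\|\nabla u\|_3\|\sqrt m\xi\|_2\|\nabla\xi\|_2.$$
Gronwall's lemma gives, for every $t_0$,
$$\|\sqrt m\xi(t_0)\|_2+\|\nabla\xi\|_{L^2(t_0,T;L^2)}\le C\|\varphi\|_{L^2(t_0,T;H^{-1})}.$$
We integrate \eqref{ident} over $(t_0,T)$. Since $\varphi$ is arbitrary, for a.e.\ $t_0$
$$\|\dot U\|_{L^2(t_0,T;H^1_0)}\le C\big(1+\|\sqrt m\dot U(t_0)\|_2\big).$$
By \eqref{unif}, we can choose $t_0\in(0,t)$ so that the right side is at most $Ct^{-1/2}$. Since $\|W\|_{W^{2,4}}\le C\|m\dot U\|_2^{1/4}\|\dot U\|_6^{3/4}$, we conclude that
$$\|W\|_{L^2(t,T;W^{2,4})}\le Ct^{-3/8}.$$
This bound passes to $w$ as $\delta\to0$. Applying the Cauchy--Schwarz inequality on the intervals $(2^{-k-1}t,2^{-k}t)$ and summing in $k$ finishes the proof.
\end{proof}

\subsection{The equation along the linear flows}
We now take data as in Theorem \ref{main}. Towards a contradiction, suppose that a weak solution on $(0,t_*)$ satisfies $\rho\le M$.

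Fix $\beta>0$ so small that the closed $\beta$-neighborhood $\mathcal N$ of $B([0,z_*])$ lies in $\{b_d>0\}$, and that $[B_d(z_*)-\beta,B_d(z_*)+\beta]$ does not meet $[M^{-2},M^2]$. Choose $\Lambda\ge1$, a power of $2$, with $|F_b|,|F_b^{-1}|\le\Lambda$ on $\mathcal N$. Put $\ell=1/(2\Lambda^2)$. Constants $C$ may depend on $\Omega$, the physical parameters, $M$, $f$, $z_*$, $\beta$ and $\Lambda$. They do not depend on $\eta$, $N$, $c_j$, $\alpha_j$ or the solution.

By \eqref{hyp}, $S\ge1/\eta$. So $t_*\le\eta z_*$, and $N\to\infty$ as $\eta\to0$. For small $\eta$, Proposition \ref{inertia} applies, and $h=\|w\|_{W^{2,4}}$ satisfies $\int_0^{t_*}h\le Ct_*^{1/8}$.

For $0\le j\le N$, let $\zeta_j(t)$ be the sum of $\partial_dw(t,0)$ and the vector given by Lemma \ref{scale} with $p=P(t)$ and $r=r_j$. Since $W^{2,4}\subset C^{1,1/4}$,
\begin{gather}
\Big|\zeta_j-\int_{\Omega\setminus B_{r_j}}PK\Big|\le C(1+h),\label{zeta}\\
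\|\nabla u-\zeta_j\otimes e_d\|_{(r_j)}+r_j^{-1}\|u-x_d\zeta_j\|_{(r_j)}\le C\omega_j,\label{lin}
\end{gather}
where
$$\omega_j(t)=\sum_{i\ge0}2^{-i}\osc(P(t),2^ir_j)+r_j^{1/4}h(t)\le C(1+h(t)).$$

Let $F_j(t)$ be the flow of the linear field $x_d\zeta_j(t)$, and $J_j=\det F_j$. Then $F_j=F_{b_j}$, where $J_j$ is the last component of $b_j$ and
$$\frac{db_j}{dt}=J_j\zeta_j,\qquad b_j(0)=e_d.$$
We put $s_j=\log2\sum_{i<j}\alpha_i$, so that $s_N=S$, and
$$D(t)=\max_{0\le j\le N}|b_j(t)-B(ts_j)|.$$
The function $D$ is continuous and $D(0)=0$. Let $[0,t_1]\subset[0,t_*]$ be the largest interval on which $D\le\beta$. On this interval we estimate
$$E(t)=\sum_{j<N}E_j(t),\qquad E_j=\big\|P-J_j^{-\gamma}\big(c_j+\alpha_jf\circ F_j^{-1}\big)\big\|_{(\ell r_j)}.$$

\begin{lemm}\label{transport}
For every $\nu\in(0,1)$ there is a constant $C_\nu$ such that, if $\eta$ is small depending on $\nu$, then $E\le(C\nu+C_\nu\eta)S$ on $[0,t_1]$.
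\end{lemm}

\begin{proof}
Choose $\tilde f\in C_c^\infty(\R^d)$ with $|\tilde f|\le1$ and $\|f-\tilde f\|_{L^2(B_1)}\le\nu$. Fix $j<N$, and drop the index from $r_j$, $F_j$, $J_j$ and $\zeta_j$. Set
\begin{equation}\label{Phi}
\tilde P=J^{-\gamma}\big(c_j+\alpha_j\tilde f(F^{-1}x/r)\big),\qquad\Phi=\chi(\Lambda F^{-1}x/r).
\end{equation}
The function $\Phi$ is supported in $B_r$ and equals $1$ on $B_{\ell r}$. Also
$$\partial_t\Phi+x_d\zeta\cdot\nabla\Phi=0,\qquad\partial_t\tilde P+x_d\zeta\cdot\nabla\tilde P+\gamma\zeta_d\tilde P=0.$$
By \eqref{ren}, the difference $Q=P-\tilde P$ satisfies
\begin{multline*}
\partial_tQ^2+\dv(Q^2u)=(1-2\gamma)Q^2\dv u\\
-2Q\big[(u-x_d\zeta)\cdot\nabla\tilde P+\gamma\tilde P(\dv u-\zeta_d)\big].
\end{multline*}
We test with $\Phi^2$ and put $I=r^{-d}\int_\Omega Q^2\Phi^2$. We have $|Q|+|\tilde P|+r|\nabla\Phi|\le C$ and $r|\nabla\tilde P|\le C_\nu$. So \eqref{lin} gives
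$$\frac{dI}{dt}\le(1-2\gamma)\zeta_dI+C_\nu\omega_j\sqrt I.$$
The coefficient $\zeta_d$ is large. However, $dJ/dt=\zeta_dJ$, so the integrating factor is $J^{2\gamma-1}$, which is bounded above and below on $[0,t_1]$. Integrating, and then replacing $\tilde f$ by $f$, we obtain
\begin{equation}\label{Ej}
E_j(t)\le C\|P(\rho_0)-c_j-\alpha_jf\|_{(r_j)}+C\nu\alpha_j+C_\nu\int_0^t\omega_j.
\end{equation}

It remains to sum the $\omega_j$. A radius $2^ir_j\le\ell r_0$ has the form $\ell r_k$ with $0\le k<N$, and $\osc(P,\ell r_k)\le E_k+C\alpha_k$. For larger radii we use $\osc\le C$. These contribute at most $C\min\{1,r_j/(\ell r_0)\}$ to $\omega_j$, which is summable in $j$. Since $S\ge1$,
$$\sum_{j<N}\omega_j\le C(E+S+h).$$
We sum \eqref{Ej}, and use \eqref{hyp} and $\int_0^{t_*}(S+h)\le C$. This gives
$$E(t)\le C(\eta+\nu)S+C_\nu+C_\nu\int_0^tE.$$
Take $\eta$ so small that $C_\nu t_*\le1$. The lemma follows from Gronwall's lemma and $1\le\eta S$.
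\end{proof}

\subsection{Comparison with the model}
Consider the integral of $PK$ over $\Omega\cap\{\ell r_{i+1}<|x|<\ell r_i\}$. Replacing $P$ by $J_i^{-\gamma}(c_i+\alpha_if\circ F_i^{-1})$ costs $O(E_i)$. Replacing $\Omega$ by the half-space then costs $O(r_i)$. The constant $c_i$ contributes nothing, so by \eqref{G} the integral equals
$$(s_{i+1}-s_i)\mathcal G(b_i)+O(E_i+r_i).$$
Summing over $i<j$ and using \eqref{zeta}, we get on $[0,t_1]$
\begin{equation}\label{discrete}
\Big|\zeta_j-\sum_{i<j}(s_{i+1}-s_i)\mathcal G(b_i)\Big|\le C(E+1+h).
\end{equation}

On the other hand, \eqref{model} gives
$$\frac d{dt}B(ts_j)=B_d(ts_j)\,\zeta_j^*,\qquad\zeta_j^*=\int_0^{s_j}\mathcal G(B(ts))\,ds,\qquad|\zeta_j^*|\le CS.$$
The function $\mathcal G\circ B$ is Lipschitz on $[0,z_*]$, and $s_{i+1}-s_i\le C$. So $\zeta_j^*$ differs from its Riemann sum at the points $s_i$ by at most $CtS\le C$. Since $\mathcal G$ is Lipschitz on $\mathcal N$, \eqref{discrete} implies
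$$|\zeta_j-\zeta_j^*|\le C(SD+E+1+h).$$
Consequently
$$D(t)\le C\int_0^t(SD+E+1+h).$$
Since $St_*=z_*$, Gronwall's lemma and Lemma \ref{transport} give
$$D\le C\nu+C_\nu\eta+Ct_*^{1/8}\qquad\text{on }[0,t_1].$$
We choose $\nu$, and then $\eta$, so that the right side is at most $\beta/2$. It follows that $t_1=t_*$. In particular,
\begin{equation}\label{JN}
|J_N(t_*)-B_d(z_*)|\le\beta.
\end{equation}

\subsection{Conservation of mass}
Let $\Phi$ be as in \eqref{Phi} with $j=N$, and let $m_0=\int_{\{x_d>0\}}\Phi(0)\,dx$, which is comparable to $r_N^d$. By \eqref{mass} and \eqref{lin},
$$\Big|\frac d{dt}\int_\Omega\rho\Phi\Big|=\Big|\int_\Omega\rho(u-x_d\zeta_N)\cdot\nabla\Phi\Big|\le Cm_0(1+h).$$
Since $F_N$ preserves the half-space, $\int_\Omega\Phi(t)=m_0(J_N(t)+O(r_N))$. Both $r_N$ and $\int_0^{t_*}(1+h)$ tend to zero with $\eta$.

From $\rho_0\ge M^{-1}$ and $\rho(t_*)\le M$ we therefore obtain
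$$J_N(t_*)\ge M^{-2}-o(1)\qquad\text{as }\eta\to0.$$
In case (i), this contradicts \eqref{JN} and the choice of $\beta$ when $\eta$ is small. In case (ii), the bounds $\rho_0\le M$ and $\rho(t_*)\ge M^{-1}$ give $J_N(t_*)\le M^2+o(1)$, which is again a contradiction. Theorem \ref{main} is proved.\qed

\section{Densities with a Jump}

The applications require an analysis of \eqref{model} for particular profiles. We begin with a general criterion.

\begin{lemm}\label{sign}
If $\mathcal G_d(B(z))<0$ for all $z>0$ in the maximal interval of existence, then $\inf B_d=0$.
\end{lemm}

\begin{proof}
The function $z\frac d{dz}\log B_d=\int_0^z\mathcal G_d(B)$ is negative and decreasing, so $B_d\le1$. If $B_d$ were bounded away from zero, the solution would be global. Then $z\frac d{dz}\log B_d\le-c<0$ for $z\ge1$, and $B_d\le z^{-c}$. This is a contradiction.
\end{proof}

\begin{lemm}\label{jump}
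Let $f=\mathbf 1_{\{x_1>x_d\cot\theta\}}$. If $\theta\ge\pi/2$, then $\inf B_d=0$. For every $\theta\in(0,\pi)$, either $\inf B_d=0$ or $\sup B_d=\infty$.
\end{lemm}

\begin{proof}
In the second formula of \eqref{G}, the integration is over $\{y_1>\sigma\}$, where $\sigma=(\cot\theta+b_1)/b_d$. In both dimensions,
$$\int_{\{y_1>\sigma\}}\Pi(y',y_d)\,dy'=\frac12-\frac1\pi\arctan\frac{\sigma}{y_d}.$$
Differentiating in $\sigma$ and in $y_d$, we find
$$\mathcal G_1(b)=-\frac{k_1}{\pi b_d^\gamma}\,\frac1{1+\sigma^2},\qquad\mathcal G_d(b)=\frac{k_d}{\pi b_d^\gamma}\,\frac{\sigma}{1+\sigma^2}.$$
Since $\mathcal G_1<0$, we have $B_1(z)<0$ for $z>0$. If $\theta\ge\pi/2$, it follows that $\sigma<0$ for $z>0$, and Lemma \ref{sign} applies.

Now let $\theta$ be arbitrary, and suppose that $B_d$ stays between two positive constants. Then the solution is global and $|B(z)|\le C(1+z)$. Moreover $z\,dB_1/dz\le-c<0$ for $z\ge1$, so $B_1\to-\infty$. For large $z$ we thus have $-Cz\le\sigma\le-1$, and hence $\mathcal G_d(B(z))\le-c/z$. Therefore $z\frac d{dz}\log B_d\to-\infty$, which forces $B_d\to0$. This is a contradiction.
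\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that a weak solution on $(0,T)$ has $\rho$ bounded in case (I), or $\rho$ and $1/\rho$ bounded in case (II). Let $M$ be larger than these bounds, $\|\rho_0\|_\infty$, $\|1/\rho_0\|_\infty$ and $\|u_0\|_{H^1}$. Lemma \ref{jump} provides $z_*$ with $B_d(z_*)<M^{-2}$ in case (I), and with $B_d(z_*)\notin[M^{-2},M^2]$ in case (II).

Take $c_j=P(\rho_-)$ and $\alpha_j=P(\rho_+)-P(\rho_-)$. By the definition of a jump and the boundedness of $\rho_0$, we have $\|P(\rho_0)-c_j-\alpha_jf\|_{(r_j)}\to0$. So the left side of \eqref{hyp} is $o(N)$, while $S$ is a positive multiple of $N$. For large $N$, \eqref{hyp} holds and $t_*<T$. This contradicts Theorem \ref{main}.
\end{proof}

\section{Continuous and Smooth Densities}

\subsection{The profile}
In this section $f(x)=x_d/|x|$. If $b'=0$, then $\mathcal G_i(b)=0$ for $i<d$ by symmetry. So $B$ stays on the $x_d$-axis. On $\{y_d=1\}$, homogeneity gives $\partial_d\Pi=-\dv_{y'}(y'\Pi)$. Hence, for $b'=0$,
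$$\mathcal G_d(b)=k_db_d^{-\gamma}\int_{\R^{d-1}}\Pi(y',1)\;y'\cdot\nabla_{y'}(1+b_d^2|y'|^2)^{-1/2}\,dy'<0.$$
By Lemma \ref{sign}, $\inf B_d=0$. Thus Theorem \ref{main}(i) is available for every $M$.

\subsection{Proof of Theorem \ref{T2}(I)}
For each integer $n\ge1$, choose $z_n$ with $B_d(z_n)<n^{-2}$. Let $\eta_n$ be given by Theorem \ref{main} with $M=n$. Let $\mathcal U_n$ be the set of positive $\rho_0\in C(\overline\Omega)$ for which at least one of the following holds:
\begin{enumerate}
\item $\max\rho_0>n$ or $\min\rho_0<1/n$;
\item for some $N$ and some $c_j,\alpha_j\in[0,P(n)]$, inequality \eqref{hyp} holds strictly with $\eta=\eta_n$, and $S>nz_n$.
\end{enumerate}
The set $\mathcal U_n$ is open.

To see that it is dense, take $\rho_0$ for which (1) fails. After a small uniform change, we may assume that $P(\rho_0)$ equals the constant $c=P(\rho_0(0))$ on some $\Omega_{r_k}$. Add to $P(\rho_0)$ the function
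$$\alpha\,\chi(x/r_k)\big(1-\chi(x/r_N)\big)f(x),$$
with $\alpha>0$ as small as we like, and take $c_j=c$ and $\alpha_j=\alpha$. For $k<j<N$, the $j$th norm in \eqref{hyp} is at most $C2^{-(N-j)d/2}$. So the left side of \eqref{hyp} is bounded independently of $N$, while $S=N\alpha\log2$. Hence (2) holds for large $N$.

By Baire's theorem, $\bigcap_n\mathcal U_n$ is a dense $G_\delta$. Let $\rho_0$ belong to it, and suppose that a weak solution on $(0,T)$ has bounded density. Take $n$ larger than this bound, $1/T$, $\|u_0\|_{H^1}$, $\max\rho_0$ and $1/\min\rho_0$. Then (2) holds and $t_*<1/n<T$, which contradicts Theorem \ref{main}(i).\qed

\subsection{Proof of Theorem \ref{T2}(II) and (III)}
For small $\alpha>0$, define $\rho_0$ by
\begin{equation}\label{data}
P(\rho_0)=P(1)+\alpha\,\varpi(|x|)\frac{x_d}{|x|}.
\end{equation}
By the concavity of $\varpi$, the function $\rho_0$ has modulus of continuity $C\alpha\varpi$, and $\|\rho_0-1\|_\infty\le C\alpha$. Take $c_j=P(1)$ and $\alpha_j=\alpha\varpi(r_j)$. Splitting $\Omega_{r_j}$ into dyadic annuli gives
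$$\|P(\rho_0)-c_j-\alpha_jf\|_{(r_j)}\le C\alpha\sum_{i\ge0}2^{-id/2}\big(\varpi(r_j)-\varpi(r_{j+i+1})\big).$$
The sum over $j$ telescopes, and is at most $C\alpha\varpi(r_0)\sum_i(i+1)2^{-id/2}$. On the other hand, $S\to\infty$ as $N\to\infty$, because $\int_0^1\varpi(s)\,ds/s=\infty$. So for any $\eta$, \eqref{hyp} holds for large $N$, and $t_*\to0$. Applying Theorem \ref{main}(i) with arbitrarily large $M$ proves (II).

For (III), take $\varpi(s)=1/\log(R/s)$ for $s\le4\operatorname{diam}\Omega$, with $R$ large, and extend it concavely. On a ball containing $\overline\Omega$, formula \eqref{data} gives
\begin{equation}\label{symbol}
|\nabla^k(\rho_0-1)|\le C_k\,\alpha\,\varpi(|x|)\,|x|^{-k},\qquad k\ge0.
\end{equation}
In particular $\|\rho_0-1\|_{W^{1,d}}\le C\alpha$.

For the Besov norm, use a dyadic partition of unity to write $\rho_0-1=\sum_{j\ge0}g_j$ on $\Omega$. Here $g_j$ is supported where $|x|$ is comparable to $2^{-j}$, and $|\nabla^kg_j|\le C_k\alpha2^{jk}/(1+j)$. The Littlewood--Paley blocks satisfy
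$$2^{qd/p}\|\Delta_qg_j\|_{L^p(\R^d)}\le C\alpha\,\frac{2^{-|q-j|}}{1+j}.$$
For $q\ge j$ this follows from the derivative bounds, and for $q<j$ from Bernstein's inequality and the $L^1$ norm of $g_j$. Since $(1+j)^{-1}\in\ell^r$ for $r>1$, Young's inequality gives $\|\rho_0-1\|_{B^{d/p}_{p,r}}\le C\alpha$. Taking $\alpha$ small proves (III).\qed

\subsection{Proof of Theorem \ref{T3}}
Keep the last choice of $\varpi$, and multiply the second term of \eqref{data} by $1-\chi(x/r_N)$. The resulting density is smooth and satisfies \eqref{symbol} uniformly in $N$. So we can fix $\alpha$, independently of $N$, such that $\|\rho_0-1\|_{X\cap L^\infty}\le\epsilon$ and $1/2\le\rho_0\le2$.

The cut-off changes the $j$th norm in \eqref{hyp} by at most $C2^{-(N-j)d/2}$. Thus the left side of \eqref{hyp} remains bounded, while $S\to\infty$. We apply Theorem \ref{main}(i) with $M=2/\epsilon$, taking $N$ so large that \eqref{hyp} holds and $t_*<\epsilon$.\qed

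\section{Conclusion}

At a no-slip wall, the effective viscous flux contains a singular integral of the pressure, and this rules out a theory of merely bounded densities. The proof used three facts. On each scale around a boundary point the velocity is close to a linear field. These linear fields follow the model equation \eqref{model}. For suitable profiles, the model compresses the fluid by an arbitrarily large factor. It remains open to determine the best integrability of the density at positive times for the data constructed here, and whether the weak solutions issuing from them are unique.

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964).

\bibitem{CaiLi} G. Cai, J. Li, \emph{Existence and exponential growth of global classical solutions to the compressible Navier--Stokes equations with slip boundary conditions in 3D bounded domains}, arXiv:2102.06348.

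\bibitem{CMZ} Q. Chen, C. Miao, Z. Zhang, \emph{On the ill-posedness of the compressible Navier--Stokes equations in the critical Besov spaces}, Rev. Mat. Iberoam. 31 (2015).

\bibitem{DFP} R. Danchin, F. Fanelli, M. Paicu, \emph{A well-posedness result for viscous compressible fluids with only bounded density}, Anal. PDE 13 (2020).

\bibitem{DM} R. Danchin, P. B. Mucha, \emph{Compressible Navier--Stokes equations with ripped density}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{DT} R. Danchin, P. Tolksdorf, \emph{Critical regularity issues for the compressible Navier--Stokes system in bounded domains}, Math. Ann. 387 (2023).

\bibitem{Des} B. Desjardins, \emph{Regularity of weak solutions of the compressible isentropic Navier--Stokes equations}, Comm. Partial Differential Equations 22 (1997).

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

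\bibitem{EJ} T. M. Elgindi, I.-J. Jeong, \emph{Ill-posedness for the incompressible Euler equations in critical Sobolev spaces}, Ann. PDE 3 (2017).

\bibitem{EJpatch} T. M. Elgindi, I.-J. Jeong, \emph{On singular vortex patches, I: Well-posedness issues}, arXiv:1903.00833.

\bibitem{EJo} T. M. Elgindi, M. J. Jo, \emph{Cusp formation in vortex patches}, arXiv:2504.02705.

\bibitem{EM} T. M. Elgindi, N. Masmoudi, \emph{$L^\infty$ ill-posedness for a class of equations arising in hydrodynamics}, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem{ES} T. M. Elgindi, K. R. Shikh Khalil, \emph{Strong ill-posedness in $L^\infty$ for the Riesz transform problem}, Anal. PDE (2025).

\bibitem{FanLi} X. Fan, J. Li, \emph{Global classical solutions to 3D compressible Navier--Stokes system with vacuum in bounded domains under non-slip boundary conditions}, arXiv:2112.13708.

\bibitem{FJN} E. Feireisl, B. J. Jin, A. Novotn\'y, \emph{Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system}, J. Math. Fluid Mech. 14 (2012).

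\bibitem{FNP} E. Feireisl, A. Novotn\'y, H. Petzeltov\'a, \emph{On the existence of globally defined weak solutions to the Navier--Stokes equations}, J. Math. Fluid Mech. 3 (2001).

\bibitem{Hoff95} D. Hoff, \emph{Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data}, J. Differential Equations 120 (1995).

\bibitem{Hoff05} D. Hoff, \emph{Compressible flow in a half-space with Navier boundary conditions}, J. Math. Fluid Mech. 7 (2005).

\bibitem{HP} D. Hoff, M. Perepelitsa, \emph{Instantaneous boundary tangency and cusp formation in two-dimensional fluid flow}, SIAM J. Math. Anal. 41 (2009).

\bibitem{HLX} X. Huang, J. Li, Z. Xin, \emph{Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier--Stokes equations}, Comm. Pure Appl. Math. 65 (2012).

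\bibitem{KS} A. Kiselev, V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014).

\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford University Press, 1998.

\bibitem{MN} A. Matsumura, T. Nishida, \emph{Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids}, Comm. Math. Phys. 89 (1983).

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022).

\bibitem{Per} M. Perepelitsa, \emph{Weak solutions of the Navier--Stokes equations for compressible flows in a half-space with no-slip boundary conditions}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{SWZ} Y. Sun, C. Wang, Z. Zhang, \emph{A Beale--Kato--Majda blow-up criterion for the 3-D compressible Navier--Stokes equations}, J. Math. Pures Appl. 95 (2011).

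\bibitem{SZ} Y. Sun, Z. Zhang, \emph{A blow-up criterion of strong solutions to the 2D compressible Navier--Stokes equations}, Sci. China Math. 54 (2011).

\bibitem{WZ1} S. Wang, X. Zhong, \emph{Global weak solutions to the isentropic compressible Navier--Stokes equations with vacuum and unbounded density in a half-plane under Dirichlet boundary conditions}, arXiv:2601.11852.

\bibitem{WZ2} S. Wang, X. Zhong, \emph{Global weak solutions with vacuum for isentropic compressible Navier--Stokes and Navier--Stokes--Poisson equations in the unit disk under Dirichlet boundary conditions}, arXiv:2611.01792.

\end{thebibliography}

\end{document}
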